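\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Post}{\mathrm{Post}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Essential Equivalence of Sparse Graphons and Their Cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At constant average degree, different graphons can generate practically the same random graph. Bollob\'as and Riordan asked for which pairs of kernels the two graphs can be coupled to differ in $o(n)$ edges. This paper answers the question for all bounded kernels. Every such kernel has a canonical equitable quotient, its core, which is obtained from fixed points of belief propagation. Two kernels are equivalent exactly when their cores are isomorphic. Otherwise a single graph tells them apart with exponentially small error.
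\end{abstract}

\section{Introduction}
A basic question about graphon models is how much of the graphon is retained by the graph that it generates. By a \emph{kernel} we mean a bounded symmetric measurable function $W:S^2\to[0,\infty)$ on a standard probability space $(S,\mu)$. The sparse inhomogeneous random graph $G_n(W)$ of \cite{BJR} is drawn by taking i.i.d.\ types $X_1,\dots,X_n$ of law $\mu$, and then independent edges with
\[
\P(ij\in E\mid X_1,\dots,X_n)=\min\{W(X_i,X_j)/n,\,1\}.
\]
If the edge probabilities are scaled up so that the degrees diverge, one sample determines $W$ up to measure-preserving maps \cite{BCCG}. At constant degree this fails. Bollob\'as and Riordan \cite{BR} call two models \emph{essentially equivalent} if they can be coupled so that the expected edit distance is $o(n)$. Their Question 6.2 asks for which pairs of supercritical kernels this happens.

One line of work gives a necessary condition. Equivalent kernels have the same local limit, and Hladk\'y, Hng and Limbach \cite{HHL} show that this holds exactly when they are fractionally isomorphic in the sense of Greb\'ik and Rocha \cite{GR}. This settles the subcritical case, but it cannot separate two kernels with the same constant expected degree. A second line of work compares a stochastic block model with a \emph{constant} kernel. For two symmetric communities below the Kesten--Stigum (KS) threshold, Mossel, Neeman and Sly \cite{MNS} prove contiguity to the Erd\H{o}s--R\'enyi graph, and Hirst \cite{Hirst} gives a coupling with $O(\sqrt n)$ edits. For more communities, bounds are given in \cite{BMNN}, and the disassortative threshold is found in \cite{CKPZ,CEJKK}. Mossel, Sly and Sohn \cite{MSS} tie the threshold to weak recovery in general block models. Finally, Abbe, Li and Sly \cite{ALS} learn the part of a constant-degree graphon that lies above the KS threshold. They split the edges, compute non-backtracking eigenvectors on one part, and count weighted stars in the other part to estimate joint moments of the eigenfunctions.

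We know of no criterion for two kernels that both have detectable structure. The KS threshold cannot provide one, since structure below it is sometimes detectable and sometimes not \cite{BMNN}. The difficulty is that a graph may reveal some features of a kernel and hide others, and the two kinds of features interact.

This paper gives such a criterion for all bounded kernels. The held-out star counts of \cite{ALS} show that equivalent kernels agree on everything that the graph reveals, and an entropy argument shows that the remainder can be averaged out.

\section{Main Results}
We use two distances, one between kernels and one between graph models.

\begin{defn}
Let $\delta_2(U,W)$ be the infimum of $\|U(X,X')-W(Y,Y')\|_2$, where $(X,Y)$ and $(X',Y')$ are independent copies of a coupling of the two type distributions. Kernels at distance zero are \emph{isomorphic}, written $U\cong W$. Let
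\[
d_n(U,W)=\frac1n\min_{\text{couplings}}\E\,\big|E(G_n(U))\,\triangle\,E(G_n(W))\big|.
\]
The kernels are \emph{essentially equivalent}, written $U\sim W$, if $d_n(U,W)\to0$.
\end{defn}
Allowing the vertices to be relabeled, as in \cite{BR}, does not change $d_n$, because both models are exchangeable. Also $d_n\le\delta_2$.

\begin{defn}
Let $Tf(x)=\int W(x,x')f(x')\,\mu(dx')$. A sub-$\sigma$-algebra $\cA$, taken modulo null sets, is \emph{invariant} if $T$ maps $L^2(\cA)$ into itself. In that case we put $W_\cA=\E[W\mid\cA\otimes\cA]$. A \emph{quotient} of $W$ is a kernel isomorphic to some $W_\cA$.
\end{defn}
For a block model, a quotient merges blocks along an equitable partition.

\begin{thm}\label{t:main}
Every kernel $W$ has a quotient $W^\circ$ such that $W^\circ\sim W$ and $W^\circ$ is a quotient of every kernel essentially equivalent to $W$. It is unique up to isomorphism and is given by the construction of Section \ref{s:con}. For any two kernels $U$ and $W$, the following are equivalent:
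\[
\text{\rm(a) } U\sim W,\qquad\text{\rm(b) }\liminf_{n}d_n(U,W)=0,\qquad\text{\rm(c) }U^\circ\cong W^\circ.
\]
\end{thm}
We call $W^\circ$ the \emph{core} of $W$. Thus each equivalence class has one smallest member, and all its other members are equitable refinements of that one. For example, two non-isomorphic block models whose only proper quotients are constant are equivalent only if both are equivalent to the same Erd\H{o}s--R\'enyi graph.

A kernel is \emph{positive} if it is bounded away from zero. For such kernels the criterion can be stated through one number $\beta(W)$, the largest Bethe free energy of a belief propagation fixed point, defined in \eqref{e:B}.

\begin{thm}\label{t:beta}
Positive kernels $U$ and $W$ are essentially equivalent if and only if they have a common quotient $V$ with $\beta(U)=\beta(V)=\beta(W)$.
\end{thm}

\begin{cor}\label{c:test}
If $U^\circ\not\cong W^\circ$, there are $c>0$ and tests between $G_n(U)$ and $G_n(W)$ with error probabilities at most $e^{-cn}$ for all large $n$, even if an adversary first edits $cn$ edges.
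\end{cor}

\begin{cor}\label{c:KS}
Suppose $T1$ is a constant $d>0$. Let $\cA$ be the smallest invariant $\sigma$-algebra for which all eigenfunctions with eigenvalue $\lambda$ satisfying $\lambda^2>d$ are measurable. If $W_\cA=W$, then $W^\circ\cong W$.
\end{cor}
In particular, a constant-degree block model is its own core as soon as one eigenvector above the KS threshold has distinct entries, wherever the other eigenvalues lie.

\medskip\noindent\textbf{Discussion of assumptions.}
Boundedness is the only assumption in Theorem \ref{t:main}. The kernels may have infinite rank, repeated eigenvalues, zeros and non-constant degrees, and they may sit exactly at a phase transition. The framework of \cite{BR} also allows unbounded integrable kernels, and our proof does not cover those. We make no claim about contiguity or about efficient computation of the core.

\section{Construction}\label{s:con}
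Let $W$ take values in $[1/M,M]$. Throughout, $C$ denotes constants depending only on $M$, and $\ip fg=\int fg\,d\mu$. Let $\cD$ be the set of probability densities on $S$, and $\mathcal W$ the set of measurable functions $S\to[1/M,M]$, both with the $L^1$ metric.

A finite measure $\lambda$ on $\mathcal W$ defines an \emph{experiment} on a type $X\sim\mu$: given $X=x$, observe a Poisson process $\{w_j\}$ of intensity $w(x)\lambda(dw)$. Its likelihood ratio with respect to the \emph{reference} Poisson process of intensity $\lambda$ is
\[
L(x)=\exp\Big(\int(1-w(x))\,\lambda(dw)\Big)\prod_jw_j(x).
\]
Put $Z=\int L\,d\mu$. Let $\Post(\lambda)$ be the law of the posterior density $L/Z$ of $X$. Let $\psi(\lambda)=\E_{\rm ref}[Z\log Z]$ be the relative entropy of the observation with respect to the reference.

A \emph{state} is a probability measure $\pi$ on $\cD$ with $\int m\,\pi(dm)=1$. It is the law of the posterior density of $X$ when one observes $m$ drawn from $m(X)\pi(dm)$. Write $T\pi$ for the law of $Tm$. The belief propagation map is $\Gamma\pi=\Post(T\pi)$. With $\Lambda(u)=u\log u-u+1$, put
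\begin{equation}\label{e:B}
\cE(\pi,\nu)=\iint\Lambda(\ip m{Tm'})\,\pi(dm)\nu(dm'),\quad
B(\pi)=\psi(T\pi)-\tfrac12\cE(\pi,\pi),\quad
\beta(W)=\max_{\Gamma\pi=\pi}B(\pi).
\end{equation}
A fixed point attaining the maximum is \emph{optimal}. Let $\cA_\pi$ be the smallest invariant $\sigma$-algebra for which every $m$ in the support of $\pi$ is measurable.

The core of an arbitrary kernel $W$ is obtained in four steps.
\begin{enumerate}
\item For $0<\eps<1$, form the positive kernel $W^\eps=(1-\eps)(W+\eps)$. It has the same invariant $\sigma$-algebras as $W$.
\item Choose any optimal fixed point $\pi_\eps$ of $W^\eps$.
\item Form the quotient $W_{\cA_\eps}$, where $\cA_\eps=\cA_{\pi_\eps}$.
\item Let $W^\circ$ be any $L^2$ limit point of $W_{\cA_\eps}$ as $\eps\to0$.
\end{enumerate}

\noindent\textbf{Some discussion.}
The factor $1-\eps$ holds out a small fraction of the edges, as in \cite{ALS}. Suppose the other edges are used to color the vertices, and a vertex of type $x$ gets color $\ell$ with probability $c_\ell(x)$. After normalization, the number of held-out stars with leaves colored $\ell_1,\dots,\ell_k$ estimates $\int\prod_jTc_{\ell_j}\,d\mu$. Iterating the stars determines a quotient of the kernel. In \cite{ALS} the leaf weights come from non-backtracking eigenvectors. Here they come from an optimal fixed point. We show that such colors need only $o(n)$ nats of advice about the types, and the star counts concentrate well enough to absorb this advice.

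The other ingredients adapt known methods. The Bethe functional for block models appears in \cite{DKMZ}. Lemma \ref{l:cavity} is a cavity computation \cite{ASS} with pinning \cite{Mon,CKPZ}, and \cite{DM} proves a version for two communities. Lemma \ref{l:count} is an entropy count for colored configuration models, as in \cite{BC} and in Bowen's $f$-invariant \cite{Bowen}. We pass from entropy to couplings as in Marton's transport inequality \cite{Marton}. Section \ref{s:labels} uses endogeny \cite{AB}, the monotonicity of the potential along density evolution \cite{KYMP}, and the $\chi^2$ description of less noisy channels \cite{MP}.

\section{Proof Outline}
From now on we use the multigraph with $\mathrm{Poisson}(W(X_i,X_j)/n)$ edges between each pair $i<j$, and write $P_W$ for its law. It can be coupled with $G_n(W)$ with $O(1)$ expected edits, so $d_n$ changes by $O(1/n)$. Put $F_n(W)=\KL(P_W\|P_1)$, where $1$ is the constant kernel.

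\begin{lem}\label{l:cavity}
A positive kernel $W$ has an optimal fixed point, and $\limsup_nF_n(W)/n\le\beta(W)$.
\end{lem}

The main technical step replaces a fixed point by finite labels that can almost be computed from one another. For a positive kernel $V$ with operator $T$, consider the Galton--Watson tree whose root $\rho$ has a type of law $\mu$, and in which the children of a vertex of type $x$ form a Poisson process of intensity $V(x,x')\mu(dx')$. Let $\omega$ be the law of the function $V(\cdot,X)$ for $X\sim\mu$. \emph{Hints at rate $\eta$} are conditionally independent outcomes $Y_v$ of the experiment $\eta\omega$ on the types $X_v$. A label of $v$ is \emph{local} if it is a fixed function of the subtree of $v$ up to a bounded depth, with its types and hints.

\begin{lem}\label{l:labels}
Let $\pi$ be a fixed point of a positive kernel $V$, and let $0<\eps<1$. Let $\cP=(\cP_\ell)$ be a finite Borel partition of $\cD$, and put $c_\ell=\int_{\cP_\ell}m\,\pi(dm)$. There are a rate $\eta\le\eps$, a finite-valued function $y_v$ of $Y_v$, and finite-valued local labels $\xi_v,\zeta_v$ with the following properties. Here $\inn_v$ is the multiset of the labels $\zeta_u$ of the children of $v$.
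\begin{enumerate}
\item[(i)] On every tree, $\zeta_v$ is the same function of $(\xi_v,y_v,\inn_v)$.
\item[(ii)] Some function of $(y_\rho,\inn_\rho)$ equals $\xi_\rho$ with probability at least $1-\delta$. Here $0<\delta<1/2$ and $\delta\log(K/\delta)\le\eps$, where $K$ is the number of values of $\xi$.
\item[(iii)] The law $\nu$ of the posterior density of $X_\rho$ given $\zeta_\rho$ satisfies $B(\nu)\ge B(\pi)-C\eps$.
\item[(iv)] Some randomized function $\phi$ of $(y_\rho,\inn_\rho)$ satisfies $\sum_\ell\|\P(\phi=\ell\mid X_\rho=\cdot\,)-c_\ell\|_1\le\eps$.
\end{enumerate}
\end{lem}

Now let $W$ be positive and $V=W_\cA$. Regard $V$ as a kernel on the factor space defined by $\cA$, so that each $W$-type determines a $V$-type. Draw $G\sim P_W$, order the half-edges at each vertex at random, and draw hints from the $V$-types. Give each directed edge $v\to u$ the labels $\xi,\zeta$ of the root of the tree of non-backtracking walks from $v$ that do not start along that edge.

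The \emph{profile} $s_v$ consists of $y_v$ and the ordered list of pairs (incoming $\zeta$, outgoing $\zeta$) on the half-edges of $v$. Given $s=(s_v)$, the graph is a matching that pairs half-edges marked $(a,b)$ with half-edges marked $(b,a)$. Let $R_n$ be the expected relative entropy of this matching, given $s$, with respect to a uniform such matching.

\begin{lem}\label{l:count}
In this setting,
\[
F_n(W)\ge n(B(\pi)-C\eps)+R_n+I(X;y,\zeta\mid G)-o(n).
\]
The empirical law of the profiles converges in probability to a limit that depends only on $V$ and the labels.
\end{lem}

If $\pi$ is also optimal for $W$, Lemma \ref{l:cavity} forces both nonnegative terms in the middle to be small. Smallness of $R_n$ gives the next lemma.

\begin{lem}\label{l:couple}
Let $W$ be positive and $\cA$ invariant. Then $F_n(W)/n\to\beta(W)$, and $W\sim W_\cA$ if and only if $\beta(W)=\beta(W_\cA)$. In particular $W\sim W_{\cA_\pi}$ for every optimal fixed point $\pi$.
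\end{lem}

Smallness of the mutual information, together with held-out star counts, gives the converse.

\begin{lem}\label{l:stars}
Let $U,W$ be positive with $\liminf_nd_n(U,W)=0$. Let $0<t<1$, and let $\pi$ be an optimal fixed point of $tW$. Then $W_{\cA_\pi}$ is a quotient of $U$.
\end{lem}

Section \ref{s:proofs} proves everything except Lemma \ref{l:labels}, which is proved in Section \ref{s:labels}.

\section{Proofs}\label{s:proofs}
\subsection{Preliminaries}
We use three standard facts.

\emph{Local limit.} The neighborhoods of fixed depth of two given vertices, with their types, are within $o(1)$ in total variation of two independent Galton--Watson trees. This follows from the usual exploration argument, as in \cite{BJR}. Hence empirical averages of bounded local functions converge in probability.

\emph{Concentration.} Consider independent Poisson or Bernoulli variables of total mean at most $Mn$, and a function that changes by at most $L$ when one of them changes by $1$. It deviates from its mean by $\gamma n$ with probability at most $2e^{-\kappa n}$, where $\kappa=\kappa(\gamma,L,M)>0$. This is Bernstein's inequality for the Doob martingale.

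\emph{Duality.} The quantity $nd_n(U,W)$ is the supremum of $\E_U\Phi-\E_W\Phi$ over functions $\Phi$ that change by at most $1$ under one edit. By symmetrization, $\Phi$ can be taken invariant under relabeling.

For $W$ with values in $[1/M,M]$, the likelihood ratio $dP_W/dP_1$ is the average over the types of
$\prod_{i<j}W(X_i,X_j)^{A_{ij}}e^{(1-W(X_i,X_j))/n}$, where $A_{ij}$ is the edge multiplicity. One edit changes its logarithm by at most $\log M$. For two such kernels it follows that
\begin{equation}\label{e:lip}
\KL(P_W\|P_U)+\KL(P_U\|P_W)\le Cn\,d_n(U,W),\qquad|F_n(W)-F_n(U)|\le Cn\,d_n(U,W).
\end{equation}
The first sum equals $(\E_W-\E_U)\log(dP_W/dP_U)$. The second bound follows from $F_n(W)\ge\E_W\log(dP_U/dP_1)$ and symmetry. On a common type space, $d_n(U,W)\le\|U-W\|_1$.

If $\lambda$ has mass at most $2$, an observation with $k$ points has $C^{-k-1}\le L\le C^{k+1}$. So $\Post$ and $\psi$ are weakly continuous in $\lambda$, the functional $B$ is weakly continuous, and
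\begin{equation}\label{e:L2}
\int\|m\|_2^2\,\Post(\lambda)(dm)\le C.
\end{equation}

\begin{lem}\label{l:tight}
Let $W_k\to W$ in $L^1$, all with values in $[1/M,M]$, and let $\eta_k\to0$. Suppose $\pi_k=\Post(T_k\pi_k+\eta_k\omega_k)$, where $T_k,\omega_k$ belong to $W_k$. Along a subsequence, $\pi_k$ converges to a fixed point $\pi$ of $W$, and $B_{W_k}(\pi_k)\to B_W(\pi)$.
\end{lem}
\begin{proof}
Since $\pi_k$ is a state, any kernel $W'$ with operator $T'$ satisfies $\int\|T_km-T'm\|_1\,\pi_k(dm)\le\|W_k-W'\|_1$. If $W'$ is a step function, then $T'\cD$ is relatively compact. So the measures $T_k\pi_k$ are tight, and a subsequence converges to some $\lambda$. Then $\pi_k\to\pi:=\Post(\lambda)$, and taking $W'=W$ shows that $\lambda=T\pi$. Finally $\iint|\ip m{(T_k-T)m'}|\,d\pi_k\,d\pi_k\le\|W_k-W\|_1$, which gives the convergence of $B$.
\end{proof}

If $\cA$ is invariant, the orthogonal projection $P_\cA$ onto $L^2(\cA)$ commutes with the self-adjoint operator $T$, and $W_\cA$ is the kernel of $TP_\cA$.

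\begin{lem}\label{l:quot}
For any kernel $W$, the set of all $W_\cA$ is compact in $L^2$. Two kernels that are quotients of each other are isomorphic.
\end{lem}
\begin{proof}
Let $P_k$ be the projections for a sequence of invariant $\sigma$-algebras. They preserve the finite-dimensional eigenspaces of $T$ with nonzero eigenvalues. So along a subsequence $TP_k$ converges in Hilbert--Schmidt norm to a self-adjoint operator $T'$. Let $\cA$ be generated by the functions $T'g$ with $g$ bounded.

A finite product $f=\prod_jT'g_j$, possibly empty, is the $L^2$ limit of $f_k=\prod_jTP_kg_j$. Since $P_kf_k=f_k$, we get $Tf=\lim TP_kf_k=T'f$. These products span a dense subspace of $L^2(\cA)$, and this space contains the range of $T'$. Hence $\cA$ is invariant and $T'=T'P_\cA=TP_\cA$.

For the second claim, mutual quotients have equal $L^2$ norms, and $\|W_\cA\|_2=\|W\|_2$ forces $W_\cA=W$.
\end{proof}

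\subsection{The Cavity Bound}
\begin{proof}[Proof of Lemma \ref{l:cavity}]
It suffices to find a fixed point with $B(\pi)\ge\limsup F_n/n$, since Lemma \ref{l:tight} then shows that the maximum is attained. By \eqref{e:lip} and Lemma \ref{l:tight}, we may assume that $S$ is finite, with $q$ elements.

Let $\theta$ be uniform on $\{0,\dots,\Theta-1\}$, and put $O=(\theta,X_1,\dots,X_\theta)$. Let $\cF(k,n)$ be the relative entropy, conditional on $O$, of the multigraph on $k$ vertices with rates $W/n$ with respect to the one with rates $1/n$. Then $|\cF(n,n)-F_n|\le\Theta\log q$. So there is a sequence of pairs $(\Theta,n)$, with $\Theta\to\infty$ and $\Theta/n\to0$, along which
\begin{equation}\label{e:incr}
\cF(n+1,n+1)-\cF(n,n)\ge\limsup_NF_N/N-o(1).
\end{equation}
Let $G_0$ be the multigraph on $[n]$ with rates $W/(n+1)$. Let $m_i$ be the posterior density of $X_i$ given $(G_0,O)$, and let $\hat\pi$ be the empirical law of the $m_i$. For distinct $i_1,\dots,i_k>\Theta$, exchangeability and the chain rule give
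\[
I(X_{i_1};X_{i_2},\dots,X_{i_k}\mid G_0,O)
=\frac1\Theta\sum_{j<\Theta}I(X_{j+1};X_{i_2},\dots,X_{i_k}\mid G_0,X_1,\dots,X_j)\le\frac{k\log q}\Theta .
\]
By Pinsker's inequality, any fixed number of random vertices have asymptotically independent types under the posterior. The type frequencies tend to $\mu$ in probability, so $\int m\,\hat\pi(dm)\to1$ in probability.

Add vertex $n+1$ to $G_0$. Under the reference law it has $\mathrm{Poisson}(n/(n+1))$ independent uniform neighbors $i_1,\dots,i_k$. Their likelihood ratio given $(G_0,O)$ is
\[
\E\Big[\int e^{\sum_{i\le n}(1-W(x,X_i))/(n+1)}\prod_{j\le k}W(x,X_{i_j})\,\mu(dx)\ \Big|\ G_0,O\Big].
\]
This is bounded by $C^{k+1}$. Up to $o(1)$ in probability, it equals the quantity $Z$ of the experiment $T\hat\pi$ at the points $Tm_{i_j}$. Thus
\[
\cF(n+1,n+1)-\cF(n,n+1)=\E\psi(T\hat\pi)+o(1).
\]
Alternatively, raise the rates in $G_0$ to $W/n$. Under the reference law this adds a Poisson number of uniform edges, with mean $1/2+o(1)$. Their likelihood ratio is $e^{(1-\iint W)/2}\prod_{ij}\ip{m_i}{Tm_j}+o(1)$, with the same kind of bound. Splitting the enlarged graph into old and new edges is the same random operation under both laws. Therefore
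\[
\cF(n,n)-\cF(n,n+1)=\tfrac12\E\cE(\hat\pi,\hat\pi)+o(1),
\]
and the left side of \eqref{e:incr} equals $\E B(\hat\pi)+o(1)$.

Let $m_i'$ and $\hat\pi'$ be the posteriors and their empirical law after vertex $n+1$ is added. The asymptotic independence shows that $m_i'-m_i\to0$ in probability for a random $i\le n$. It also shows that the law of $m'_{n+1}$ given $(G_0,O)$ is $\Gamma\hat\pi+o(1)$ in the weak topology. For continuous $g$ and $h$, exchangeability of the unrevealed vertices gives
\[
\E[g(\hat\pi')h(m'_{n+1})]=\E\Big[g(\hat\pi')\int h\,d\hat\pi'\Big]+o(1).
\]
So any limit in distribution $\pi$ of $\hat\pi$ satisfies $\E[g(\pi)(\int h\,d\Gamma\pi-\int h\,d\pi)]=0$ for all $g,h$. Hence $\pi$ is almost surely a fixed point, and $\E B(\pi)\ge\limsup F_n/n$.
\end{proof}

\subsection{Counting Labeled Graphs}
\begin{proof}[Proof of Lemma \ref{l:count}]
By invariance of $\cA$, the Galton--Watson tree of $W$ becomes that of $V$ when each type is replaced by its $V$-type. The local limit therefore gives the claim on profiles.

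Put $\alpha_a=\P(\zeta_\rho=a)$, and let $m_a$ be the posterior density given $\zeta_\rho=a$, so that $\nu=\sum_a\alpha_a\delta_{m_a}$. In the limit, the incoming labels at a vertex of $V$-type $x$ have independent Poisson counts with means $\alpha_aTm_a(x)$. The number $N_{ab}$ of half-edges marked $(a,b)$ satisfies
\[
N_{ab}/n\to e_{ab}:=\alpha_a\alpha_b\ip{m_a}{Tm_b}\quad\text{in }L^2 .
\]
Put $e_a=\sum_be_{ab}$ and $A=\sum_ae_a\log\alpha_a$. Let $k$ be the degree of vertex $1$.

We include the half-edge orderings in $G$, which does not change $F_n$. Under $P_1$, an ordered multigraph has probability $e^{-(n-1)/2}n^{-|E|}/\prod_v\deg(v)!$. Hence
\begin{equation}\label{e:c1}
F_n(W)=-H(G)+\tfrac{n-1}2+\E|E|\log n+n\E\log k!\,.
\end{equation}
The hints are independent of $G$ given $X$. So $H(y\mid G)=nH(y_1\mid X_1)+I(X;y\mid G)$, and
\begin{equation}\label{e:c2}
H(G)\le H(G,y,\zeta)-nH(y_1\mid X_1)-I(X;y,\zeta\mid G).
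\end{equation}
The triple $(G,y,\zeta)$ is determined by $s$ and the matching. The number of admissible matchings is $\prod_{a<b}N_{ab}!\prod_a(N_{aa}-1)!!$. Since $\sum_{a,b}N_{ab}=2|E|$, Stirling's formula gives
\begin{align}
H(G,y,\zeta)&\le nH(s_1)+\E|E|\log n+\frac n2\sum_{a,b}e_{ab}(\log e_{ab}-1)-R_n+o(n)\notag\\
&=nH(s_1)+\E|E|\log n+n\big(A+\tfrac12\cE(\nu,\nu)-\tfrac12\big)-R_n+o(n).\label{e:c3}
\end{align}

We bound $H(s_1)$ in three parts. Entropies of these lists pass to the local limit, because the alphabet is finite and the lengths have bounded second moments.

First consider the ordered list of incoming labels. Compare it with a list of $\mathrm{Poisson}(1)$ length with i.i.d.\ entries of law $\alpha$. The limiting relative entropy is $\psi(T\nu)$. So the list has entropy $-\psi(T\nu)+1+\E\log k!-A+o(1)$.

Second, $H(y_1)\le H(y_1\mid X_1)+C\eta$. Indeed, given $X_1$, the hints have relative entropy at most $C\eta$ with respect to their reference law.

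Third, by (i), the outgoing labels $\zeta$ are determined by the preceding data and the outgoing labels $\xi$. Predict each outgoing $\xi$ from $y_1$ and the other incoming labels, using (ii). The type at the tail of an edge has bounded density, so the expected number of errors is at most $C\delta+o(1)$. Encode each $\xi$ with probability $1-\delta$ for the predicted value and $\delta/K$ for each other value. The expected cost is at most $C\delta\log(K/\delta)+o(1)\le C\eps+o(1)$.

Altogether,
\[
H(s_1)\le-\psi(T\nu)+1+\E\log k!-A+H(y_1\mid X_1)+C\eps+o(1).
\]
Substituting this into \eqref{e:c1}--\eqref{e:c3} yields
\[
F_n(W)\ge n(B(\nu)-C\eps)+R_n+I(X;y,\zeta\mid G)-o(n),
\]
and (iii) finishes the proof.
\end{proof}

\subsection{Coupling a Kernel with a Quotient}
\begin{proof}[Proof of Lemma \ref{l:couple}]
Lemmas \ref{l:cavity} and \ref{l:count}, with $V=W$, give $F_n(W)/n\to\beta(W)$. By \eqref{e:lip}, equivalent positive kernels have the same $\beta$.

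Conversely, let $V=W_\cA$ and suppose $\beta(V)=\beta(W)$. Take labels for an optimal fixed point of $V$, and apply Lemma \ref{l:count} to both $P_W$ and $P_V$. In both models $R_n\le C\eps n+o(n)$.

Let $\Phi$ be invariant under relabeling and change by at most $1$ under one edit. Extend it to multigraphs with loops by ignoring the loops. Let $\bar\Phi(s)$ be its mean under the uniform matching with profiles $s$. Expose that matching one pair at a time. A switching changes at most four edges, so the martingale differences are bounded by $4$. Thus $\log\E e^{r(\Phi-\bar\Phi(s))}\le8r^2|E|$ for all real $r$. The variational formula for relative entropy then gives, in either model,
\[
|\E\Phi(G)-\E\bar\Phi(s)|\le\inf_{r>0}\big(R_n/r+8r\E|E|\big)\le C\sqrt\eps\,n+o(n).
\]

Now take independent profile sequences $s$ and $s'$ from the two models. Their empirical laws have the same limit, and the degrees are uniformly integrable. So after relabeling they agree except at vertices that carry $o(n)$ half-edges in expectation. Among the common half-edges, keep a largest set that can be perfectly matched within itself. This discards $o(n)$ half-edges in expectation.

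From a uniform matching for $s$, retain the pairs inside the kept set, and match the other kept half-edges uniformly. By symmetry the result is a uniform matching of the kept set. It differs from the original matching in $o(n)$ edges in expectation. The same holds for $s'$, so $|\E\bar\Phi(s)-\E\bar\Phi(s')|=o(n)$, uniformly in $\Phi$. By duality, $\limsup d_n(V,W)\le C\sqrt\eps$. Since $\eps$ is arbitrary, $V\sim W$.

Finally, the operators of $W$ and $W_\cA$ agree on $\cA$-measurable functions. So the fixed points of $W_\cA$ are exactly the fixed points of $W$ supported on $\cA$-measurable densities, with the same values of $B$. If $\pi$ is optimal, this gives $\beta(W_{\cA_\pi})=\beta(W)$.
\end{proof}

\subsection{Held-out Star Counts}
\begin{proof}[Proof of Lemma \ref{l:stars}]
Fix a finite partition $\cP$ of $\cD$, and let $c=(c_\ell)$ be as in Lemma \ref{l:labels}. Then $c_\ell\ge0$ and $\sum_\ell c_\ell=1$. Let $\tau$ be a finite rooted tree whose non-root vertices are colored. If the children of the root have colors $\ell_j$ and subtrees $\tau_j$, define
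\[
f_\tau=\prod_jT(c_{\ell_j}f_{\tau_j}),\qquad h_\tau(W,c)=\int f_\tau\,d\mu,
\]
where $T$ is the operator of $W$ and the empty product is $1$.

Let $\mathcal S$ be the set of sequences $(h_\tau(U,c'))_\tau$, where $c'$ ranges over nonnegative families with sum $1$ on the type space of $U$. These families form a weakly compact set in $L^2$. The operator of $U$ is compact, so by induction each $h_\tau$ is weakly continuous in $c'$. Hence $\mathcal S$ is compact in the product topology.

\emph{Step 1: the sequence $(h_\tau(W,c))_\tau$ lies in $\mathcal S$.}
Split a sample of $P_W$ into $G$ and $G'$ by placing each edge in $G$ with probability $t$. Given the types, $G$ and $G'$ are independent, with kernels $tW$ and $(1-t)W$. Label $G$ using Lemma \ref{l:labels} for $tW$, $\pi$, $\cP$ and a small $\eps$. Color each vertex by the rule in (iv), and call the coloring $\phi$. As $\pi$ is optimal, Lemmas \ref{l:cavity} and \ref{l:count} give
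\[
I(\phi;G'\mid G)\le I(\phi;X\mid G)\le C\eps n+o(n).
\]
Let $\P$ be the law of $(G,G',\phi)$. Define $\mathbb Q$ by splitting a sample of $P_U$ in the same way, and then drawing $\phi$ from $\P(\phi\mid G)$. By \eqref{e:lip}, along a subsequence,
\begin{equation}\label{e:PQ}
\KL(\P\|\mathbb Q)=\KL(P_W\|P_U)+I(\phi;G'\mid G)\le C\eps n+o(n).
\end{equation}
Under both laws, $G'$ is independent of $\phi$ given the types of the respective model.

Fix finitely many trees and $\gamma>0$. Let $\hat h_\tau$ count the color-respecting embeddings of $\tau$ in $G'$ whose vertices all have degree at most $\Delta$ in $G'$, divided by $n(1-t)^{|E(\tau)|}$. Choose $\Delta$ large in terms of $\gamma$, $M$, $t$ and the trees. Given the types and $\phi$, the mean of $\hat h_\tau$ is then within $\gamma+o(1)$ of the value of $h_\tau$ for the $n\times n$ matrix of sampled kernel values and the coloring $\phi$. One edit changes $n\hat h_\tau$ by a bounded amount, so $\hat h_\tau$ is exponentially concentrated around this mean.

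Under $\P$, the local limit and (iv) show that $\hat h_\tau$ is within $4\gamma$ of $h_\tau(W,c)$ with high probability, if $\eps$ is small enough. Here we approximate $W$ in $L^1$ by a step function to pass from the matrix to the kernel.

Under $\mathbb Q$, choose a step function $U'$ with $\|U-U'\|_1\le\gamma'$. By the bounded differences inequality, the following holds outside an event of exponentially small probability. The average of $|U-U'|$ over sampled pairs is at most $2\gamma'$, and the step frequencies are within $\gamma'$ of their means in total. For any $\phi$, let $c'_\ell$ on each step be the fraction of the vertices in that step that have color $\ell$. If $\gamma'$ is small, the matrix value of $h_\tau$ is then within $\gamma$ of $h_\tau(U,c')$.

So with $\mathbb Q$-probability at least $1-e^{-\kappa n}$, the vector $(\hat h_\tau)$ is within $4\gamma$ of the projection of $\mathcal S$. The constant $\kappa>0$ does not depend on $\eps$. Every event satisfies
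\[
\P(\text{event})\le\frac{\KL(\P\|\mathbb Q)+\log2}{\log(1/\mathbb Q(\text{event}))}.
\]
By \eqref{e:PQ}, the same closeness holds with $\P$-probability at least $1/2$ along the subsequence, once $\eps$ is small compared with $\kappa$. Hence $(h_\tau(W,c))$ is within $8\gamma$ of $\mathcal S$ on the chosen coordinates. Since $\mathcal S$ is closed, Step 1 follows.

\emph{Step 2: from moments to a common quotient.}
Take $c'$ with $h_\tau(U,c')=h_\tau(W,c)$ for all $\tau$, and define $f'_\tau$ from $(U,c')$. A product of functions $f_\tau$ is again such a function, obtained by identifying the roots. Also
\begin{equation}\label{e:tree}
Tf_\tau=\sum_\ell f_{\tau^\ell},
\end{equation}
where $\tau^\ell$ is formed by coloring the root $\ell$ and attaching a new root to it. So the $f_\tau$ generate an invariant $\sigma$-algebra $\cA_\cP$, and the $f'_\tau$ generate an invariant $\sigma$-algebra $\cB$ for $U$.

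The two families consist of bounded functions and have the same joint moments, so they have the same joint law. Thus $W_{\cA_\cP}$ and $U_\cB$ are kernels on one probability space, the space of sequences indexed by $\tau$. By \eqref{e:tree}, their operators agree on the coordinate functions, whose span is an algebra dense in $L^2$. Therefore $W_{\cA_\cP}\cong U_\cB$.

Finally, let $\cP$ run through a refining sequence that generates the Borel sets of $\cD$. The $\cA_\cP$ increase to an invariant $\sigma$-algebra $\cA'\subset\cA_\pi$. Each $Tc_\ell$ is $\cA'$-measurable, so by martingale convergence $Tm$ is $\cA'$-measurable for $\pi$-almost every $m$. The fixed point equation then shows that $m$ is too. Hence $\cA'=\cA_\pi$ and $W_{\cA_\cP}\to W_{\cA_\pi}$ in $L^2$. By Lemma \ref{l:quot}, the limit is a quotient of $U$.
\end{proof}

\subsection{Proof of the Theorems}
\begin{proof}[Proof of Theorem \ref{t:main}]
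By Lemma \ref{l:quot}, the limit point $W^\circ$ exists and is a quotient of $W$. By Lemma \ref{l:couple}, $W^\eps\sim(W^\eps)_{\cA_\eps}$. These two kernels are within $O(\eps)$ in $L^1$ of $W$ and $W_{\cA_\eps}$ respectively. Letting $\eps\to0$ gives $W\sim W^\circ$.

Suppose $\liminf d_n(U,W)=0$. Adding the same independent multigraph of rate $\eps/n$ to both models shows that $\liminf d_n(U+\eps,W+\eps)=0$. Lemma \ref{l:stars}, with $t=1-\eps$, shows that $W_{\cA_\eps}$ is a quotient of $U$. By Lemma \ref{l:quot}, so is $W^\circ$. Any two kernels with the properties stated for $W^\circ$ are quotients of each other, which proves uniqueness.

Clearly (c) implies (a), and (a) implies (b). Under (b), both $\liminf d_n(U^\circ,W)$ and $\liminf d_n(W^\circ,U)$ vanish. So $U^\circ$ and $W^\circ$ are quotients of each other, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:beta}]
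If $U\sim W$, take $V$ to be the common core. It is positive, and equivalent positive kernels have equal $\beta$. Conversely, $\beta=\lim F_n/n$ is invariant under isomorphism, so Lemma \ref{l:couple} gives $U\sim V\sim W$.
\end{proof}

\subsection{Proof of the Corollaries}
\begin{proof}[Proof of Corollary \ref{c:test}]
By Theorem \ref{t:main} and duality, there are $\gamma>0$ and $1$-Lipschitz functions $\Phi_n$ whose means under $G_n(U)$ and $G_n(W)$ differ by at least $\gamma n$, for all large $n$. Given the types, $\Phi_n$ is exponentially concentrated at scale $n$. Its conditional mean changes by $O(1)$ when one type changes, so this mean is exponentially concentrated too. Compare $\Phi_n$ with the midpoint of the two means. Editing $\gamma n/4$ edges moves $\Phi_n$ by at most $\gamma n/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:KS}]
Only finitely many eigenvalues satisfy $\lambda^2>d$. For small $\eps$, their eigenfunctions orthogonal to $1$ satisfy the same strict inequality for $V=W^\eps$. Write $d$ and $\lambda$ now for the degree and eigenvalues of $V$. Let $\pi$ be optimal for $V$, and let $\pi_\eta$ be as in Section \ref{s:hints}. By \eqref{e:Beta} and Lemma \ref{l:tight}, a limit point $\pi'$ of $\pi_\eta$ as $\eta\to0$ is also optimal.

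Let $f$ be one of these eigenfunctions, with $\|f\|_2=1$. Consider the Kesten--Stigum estimator \cite{KS}
\[
S_r=\lambda^{-1}\sum_{|v|=r}\sum_{w\in Y_v}\ip fw .
\]
The Poisson mean and variance formulas give
\[
\E[S_rf(X_\rho)]=\eta\lambda^{r+1},\qquad\E S_r^2=\eta d^{r+1}+\eta^2\sum_{k=0}^rd^k\lambda^{2(r+1-k)}.
\]
The state $\pi_\eta$ is the posterior law for an observation that includes all hints (Section \ref{s:msg}). By Cauchy--Schwarz and $r\to\infty$, we get $\int\ip mf^2\pi_\eta(dm)\ge1-d/\lambda^2$. The same bound holds for $\pi'$, so $P_{\cA_{\pi'}}f\ne0$.

This projection preserves each of the eigenspaces under consideration, so it is the identity on them. Hence $\cA_{\pi'}\supset\cA$. Choosing $\pi_\eps=\pi'$ in the construction gives $W_{\cA_\eps}=W$ for all small $\eps$.
\end{proof}

\section{Proof of Lemma \ref{l:labels}}\label{s:labels}
In this section $T$ is the operator of $V$. We first move $\pi$ to a fixed point with hints. We then show that its message at the root is determined by a finite quantization of the other messages, and also by the types and hints.

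\subsection{Adding Hints}\label{s:hints}
Write $\nu\preceq\nu'$ if the two states have a coupling with $m=\E[m'\mid m]$. In that case the experiment $T\nu$ can be simulated from $T\nu'$ by replacing each point with its coarse version. For $0<\eta\le1$ put $\Gamma_\eta\nu=\Post(T\nu+\eta\omega)$. This map is increasing in $\nu$ and in $\eta$. The quantities $\psi(T\nu)$, $\cE(\nu,\nu)$ and
\[
q_f(\nu):=\int\ip mf^2\,\nu(dm)\qquad(f\text{ bounded})
\]
are increasing in $\nu$.

Since $\pi\preceq\Gamma_\eta\pi$, the states $\Gamma_\eta^r\pi$ increase with $r$. They are the laws of a martingale, which is bounded in $L^2$ by \eqref{e:L2}. So they converge to a state $\pi_\eta\succeq\pi$ with $\Gamma_\eta\pi_\eta=\pi_\eta$. We claim that
\begin{equation}\label{e:Beta}
B(\pi_\eta)\ge B(\pi)-C\eta .
\end{equation}
Put $B_\eta(\nu)=\psi(T\nu+\eta\omega)-\frac12\cE(\nu,\nu)$. By the chain rule, $B\le B_\eta\le B+C\eta$. So it suffices to show that $B_\eta(\nu')\ge B_\eta(\nu)$ whenever $\nu\preceq\nu'=\Gamma_\eta\nu$.

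Attach to each point of the experiment $T\nu'$ its coarse version. The difference $\psi(T\nu'+\eta\omega)-\psi(T\nu+\eta\omega)$ is the relative entropy of the fine points, given the coarse points and the hints, with respect to a product measure. It is at least the sum of the relative entropies of the marginals. By the Mecke formula \cite{LP}, the posterior $p$ of $X$ given all observations but one point has law $\Gamma_\eta\nu=\nu'$, and this sum has mean
\[
\int\E\Big[\ip p{Tm'}\log\frac{\ip p{Tm'}}{\ip p{Tm}}\Big]\nu'(dp)=\cE(\nu',\nu')-\cE(\nu',\nu).
\]
Write $k(m,p)=\ip m{Tp}$, and take independent copies $(m_1,m_1')$ and $(m_2,m_2')$ of the coupling. Using $\log u\ge1-1/u$, we obtain
\begin{align*}
2(B_\eta(\nu')-B_\eta(\nu))&\ge\cE(\nu',\nu')-2\cE(\nu',\nu)+\cE(\nu,\nu)\\
&=\E\Big[k(m_1',m_2')\log\frac{k(m_1',m_2')\,k(m_1,m_2)}{k(m_1',m_2)\,k(m_1,m_2')}\Big]\\
&\ge\E\Big[k(m_1',m_2')-\frac{k(m_1',m_2)\,k(m_1,m_2')}{k(m_1,m_2)}\Big]=0 .
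\end{align*}
The last equality follows by conditioning on $(m_1,m_2)$. This proves \eqref{e:Beta}.

\subsection{Messages on the Tree}\label{s:msg}
Give the vertices at depth $r$ conditionally independent messages $m_v$ of law $m(X_v)\pi_\eta(dm)$. Compute the messages at smaller depths recursively: $m_v$ is the posterior density of $X_v$ given $Y_v$ and the messages of the children of $v$. Since $\pi_\eta$ is a fixed point, these laws are consistent in $r$, and they define messages on the whole tree. Then $m_\rho$ is the posterior density of $X_\rho$ given the shape of the tree, all hints and all messages.

We need a perturbation formula. Suppose we observe the shape of the tree up to depth $r$, and the outcome of an experiment at each of its vertices. If the experiment is $\eta\omega$ at depths less than $r$ and $\lambda$ at depth $r$, then the posterior at the root has law $\Gamma_\eta^r\Post(\lambda)$. For bounded $f$, let $\hat f$ be the posterior mean of $f(X_\rho)$. Under the posterior, put
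\[
p_v(w)=\E\,w(X_v),\qquad\sigma_v(w)=\mathrm{Cov}(f(X_\rho),w(X_v)),\qquad J_v(\lambda)=\int\frac{\sigma_v(w)^2}{p_v(w)}\,\lambda(dw).
\]
One extra point $w$ at $v$ changes $\hat f$ by $\sigma_v(w)/p_v(w)$. If we add $s\lambda$ to the experiments at all vertices in a set of levels, then $\E\hat f^2$ increases by
\begin{equation}\label{e:der}
s\,\E\sum_vJ_v(\lambda)+O(s^2).
\end{equation}
Indeed, the increase is the mean square change of $\hat f$. Let $N$ be the number of vertices involved, so that $\E N^2<\infty$. With no new point the change is $O(sN)$. With one new point it is $\sigma_v(w)/p_v(w)+O(sN)$. Two or more new points occur with probability $O(s^2N^2)$.

The error in \eqref{e:der} is uniform in the original experiments. Suppose $J_v(\lambda)\le J_v(\lambda')$ for every possible posterior. Interpolating linearly from $\lambda$ to $\lambda'$ at depth $r$ then gives
\begin{equation}\label{e:cmp}
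q_f(\Gamma_\eta^r\Post(\lambda))\le q_f(\Gamma_\eta^r\Post(\lambda')).
\end{equation}

Fix a refining sequence of finite partitions that generates the Borel sets of $\cD$. For a partition in this sequence, let $\xi_v$ be the cell containing $m_v$. Let $\bar m$ be the conditional mean of $m\sim\pi_\eta$ given its cell, and let $\bar\pi$ be the law of $\bar m$.

\begin{lem}\label{l:zero}
For every sufficiently fine partition, $m_\rho$ is almost surely a function of the shape, the hints and $(\xi_v)_{v\ne\rho}$.
\end{lem}
\begin{proof}
Put $g(x)=\sigma_v(V(\cdot,x))$. Then $J_v(\omega)\ge\|g\|_2^2/M$. Let $u=\sigma_v(Tm)=\ip gm$ and $p=p_v(Tm)$, and define $\bar u,\bar p$ in the same way from $\bar m$. With expectations over $m\sim\pi_\eta$,
\[
J_v(T\pi_\eta)-J_v(T\bar\pi)=\E\frac{\big((u-\bar u)-(p-\bar p)\bar u/\bar p\big)^2}{p}
\le M\|g\|_2^2\;\E\big(\|m-\bar m\|_2+M^2\|m-\bar m\|_1\|\bar m\|_2\big)^2 .
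\]
The last expectation does not depend on the posterior. It tends to $0$ as the partition is refined, by \eqref{e:L2}, martingale convergence and the bound $\|m-\bar m\|_1\le2$. So for all fine partitions, $J_v(T\pi_\eta)\le J_v(T\bar\pi+\eta\omega)$ for every posterior. Now \eqref{e:cmp} and $\Gamma\pi_\eta\succeq\Gamma\pi=\pi$ give
\[
q_f(\Gamma_\eta^{r+1}\bar\pi)\ge q_f(\Gamma_\eta^r\Gamma\pi_\eta)\ge q_f(\Gamma_\eta^r\pi)\longrightarrow q_f(\pi_\eta).
\]
Consider the conditional mean of $\ip{m_\rho}f$ given the shape up to depth $r+1$, the hints up to depth $r$, and the cells at depth $r+1$. Its mean square error is $q_f(\pi_\eta)-q_f(\Gamma_\eta^{r+1}\bar\pi)$, which tends to $0$. A countable family of functions $f$ determines $m_\rho$.
\end{proof}

\begin{lem}\label{l:endo}
For almost every $\eta\in(0,1)$, the message $m_\rho$ is almost surely a function of the tree with its types and hints.
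\end{lem}
\begin{proof}
For each bounded $f$, the function $\eta\mapsto q_f(\pi_\eta)$ is nondecreasing. Choose $\eta$ at which it is differentiable for all $f$ in a countable determining family. Monotonicity and continuity of $\Gamma_\eta$ give $q_f(\pi_{\eta+s})\ge q_f(\Gamma_{\eta+s}^{R+1}\pi_\eta)$. Apply \eqref{e:der} with additional hints at all depths up to $R$, and let $s\to0$. We get
\[
\sum_{r\le R}\E\sum_{|v|=r}J_v(\omega)\le\frac{d}{d\eta}q_f(\pi_\eta)<\infty .
\]
Here $J_v$ is computed given the shape, hints and messages. It does not depend on $R$, because the messages at depth $|v|+1$ summarize all deeper observations. So $\E\sum_{|v|=r}J_v(\omega)\to0$. Moreover $J_v(T\pi_\eta)\le J_v(\omega)$, by joint convexity of $(u,p)\mapsto u^2/p$ and $\int m\,\pi_\eta(dm)=1$.

Let $\mathcal G_r$ be generated by the tree up to depth $r$, with its types and hints. Given $\mathcal G_r$, the messages of the children of the depth-$r$ vertices $v$ form a Poisson process, with intensity $Tm(X_v)\pi_\eta(dm)$ at $v$. The Poincar\'e inequality for Poisson processes \cite{LP} bounds the variance of a functional by the mean square effect of adding one point, integrated against the intensity. Hence
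\[
\E\,\mathrm{Var}\big(\ip{m_\rho}f\mid\mathcal G_r\big)\le\E\sum_{|v|=r}\int\frac{\sigma_v(Tm)^2}{p_v(Tm)^2}\,Tm(X_v)\,\pi_\eta(dm)=\E\sum_{|v|=r}J_v(T\pi_\eta)\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Choice of the Labels}
Choose $\eta\le\eps$ as in Lemma \ref{l:endo}. Take a coupling $(m,m')$ that witnesses $\pi\preceq\pi_\eta$, and put $\kappa_\ell(m')=\P(m\in\cP_\ell\mid m')$. Then $\int m'\kappa_\ell(m')\,\pi_\eta(dm')=c_\ell$. So choosing color $\ell$ with probability $\kappa_\ell(m_\rho)$ gives exactly the conditional law $c_\ell(X_\rho)$.

Choose the partition defining $\xi$ so fine that Lemma \ref{l:zero} applies, that $\psi(T\bar\pi)\ge\psi(T\pi_\eta)-\eps$, and that replacing the $\kappa_\ell$ by their averages over cells changes them by at most $\eps/2$ in total in $L^1(\pi_\eta)$. This fixes $K$. Next choose $0<\delta<\eps/8$ with $\delta\log(K/\delta)\le\eps$.

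For a finite-valued function $y_v$ of $Y_v$ and integers $R,\Delta\ge1$, define
\[
\zeta^0_v=\xi_v,\qquad\zeta_v^{r+1}=\big(\xi_v,\ y_v,\ \{\zeta_u^r:u\text{ a child of }v\}\big),\qquad\zeta_v=\zeta_v^R,
\]
where the multiplicities in the multiset are capped at $\Delta$. These labels take finitely many values. By induction $\zeta^{r+1}_v$ determines $\zeta_v^r$, so (i) holds.

Let $R,\Delta\to\infty$ and refine $y$. The $\sigma$-algebras generated by $(y_\rho,\inn_\rho)$ then increase to the one generated by the shape, the hints and $(\xi_v)_{v\ne\rho}$, up to isomorphism of trees. By Lemma \ref{l:zero} and martingale convergence, we can fix $R,\Delta,y$ so that (ii) holds with error at most $\delta/2$. Coloring the root from the predicted cell gives (iv) with error at most $\eps/2+\delta$.

The label $\zeta_\rho$ determines $\xi_\rho$, and it is a function of the shape, hints and messages. So $\bar\pi\preceq\nu\preceq\pi_\eta$, and \eqref{e:Beta} gives
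\[
B(\nu)\ge\psi(T\bar\pi)-\tfrac12\cE(\pi_\eta,\pi_\eta)\ge B(\pi)-C\eta-\eps .
\]

It remains to make the labels local. By Lemma \ref{l:endo}, some local label agrees with $\xi_\rho$ with probability arbitrarily close to $1$. Replace $\xi$ by this label at every vertex, and recompute $\zeta$ with the same $R,\Delta,y$. Property (i) still holds. Because $V$ is bounded, the tuple $(X_\rho,\xi_\rho,\zeta_\rho,y_\rho,\inn_\rho)$ is unchanged with probability arbitrarily close to $1$. This preserves (ii) and (iv), by the slack left above. It also preserves (iii), since $\nu$ depends continuously on the law of $(X_\rho,\zeta_\rho)$ in total variation and $B$ is continuous. \qed

\end{document}
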